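\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\wM}{\widehat M}

\begin{document}

\title{Partial hyperbolicity on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a dichotomy for volume preserving partially hyperbolic diffeomorphisms of closed four-manifolds with two-dimensional unstable bundle. Either a finite cover of the manifold is a symplectic Calabi--Yau surface for both orientations, with zero Euler characteristic and first Betti number at least three, or the centre-stable bundle satisfies a linear isoperimetric inequality and the unstable bundle carries a null-homologous cycle. On a manifold of nonzero Euler characteristic, such as a K3 surface, only the second case is possible, and in the smooth case the entropy is the growth rate of lengths under the inverse map. We do not decide whether the second case occurs on such manifolds. The proof combines an adiabatic limit, driven by the dynamics, with Seiberg--Witten theory.
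\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}\label{s0}

A basic problem in smooth dynamics is to decide which closed manifolds carry partially hyperbolic diffeomorphisms, and to sort these maps into classes (cf. \cite{HP,Po}). Much is known in dimension three. Here we take up dimension four.

Let $f$ be a $C^1$ diffeomorphism of a closed connected smooth four-manifold $M$. A continuous $Df$-invariant splitting $TM=E\oplus F$ into nonzero subbundles is \emph{dominated} if there are $C>0$ and $0<\theta<1$ such that, for $x\in M$ and $n\geq1$,
\begin{equation}\label{0.1}
\|Df^n|_{E_x}\|\cdot\|Df^{-n}|_{F_{f^n(x)}}\|\leq C\theta^n .
\end{equation}
A dominated splitting is \emph{volume hyperbolic} if
\begin{equation}\label{0.2}
|\det Df^n|_E|\leq C\theta^n,\qquad |\det Df^{-n}|_F|\leq C\theta^n .
\end{equation}
We call $f$ \emph{partially hyperbolic} if it has a dominated splitting with
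\begin{equation}\label{0.3}
\|Df^{-n}|_F\|\leq C\theta^n .
\end{equation}
Then $F$ is the unstable bundle and $E$ the centre-stable bundle. We do not assume that $E$ splits further, or that it is integrable.

Let $P$ be a continuous oriented plane field, with positive unit bivector field $e_P$. A two-form $\eta$ is \emph{positive on $P$} if $\eta(e_P)>0$ everywhere, and $P$ is \emph{taut} if some smooth closed two-form is positive on it. Following Sullivan \cite{Su}, a \emph{cycle of $P$} is a closed current
\begin{equation}\label{0.4}
S(\eta)=\int \eta(e_P)\,d\mu ,
\end{equation}
where $\mu$ is a nonzero finite positive measure. We write $\supp S=\supp\mu$.

Let $\wM$ be a component of the covering of $M$ formed by the pairs of orientations of $E$ and $F$. Its degree is at most four. Some iterate of $f$ lifts to a diffeomorphism $\widehat f$ of $\wM$ which preserves the orientations of both bundles. All statements about forms and cycles refer to $\wM$.

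Our main theorem is the following dichotomy.

\begin{thm}\label{t0.1}
Let $f$ be a partially hyperbolic diffeomorphism of $M$ with $\operatorname{rk}E=\operatorname{rk}F=2$. Assume that $f$ preserves a volume or, more generally, that every point is chain recurrent and \eqref{0.2} holds. Then exactly one of the following occurs.
\begin{itemize}
\item[(I)] Both $E$ and $F$ are taut. In this case $\chi(M)=0$, the signature of $\wM$ is zero, and $b_1(\wM)\in\{3,4\}$. Each orientation of $\wM$ is induced by a symplectic form with $c_1=0$, and $\widehat f^*$ has spectral radius greater than one on $H^2(\wM;\R)$.
\item[(II)] Some exact two-form is positive on $E$, and $F$ carries a null-homologous cycle.
\end{itemize}
Case {\rm(I)} occurs if and only if $E$ carries at least one cycle.
\end{thm}

Tautness of $F$ and the existence of an exact form positive on $E$ are both $C^1$ open conditions. So the type cannot change along a path of volume preserving partially hyperbolic maps.

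\begin{ex}
A linear automorphism of $T^4$ with eigenvalues $|a_1|\geq|a_2|>|a_3|\geq|a_4|$ and $|a_2|>1$ is of type (I). So is any volume preserving partially hyperbolic map whose bundles stay close to the linear ones, as in the constructions of Bonatti--Viana \cite{BV}. Now take a hyperbolic automorphism of $T^3$ with two expanding eigenvalues. The time-one map of its suspension flow is of type (II), since here $b_1(\wM)=1$.
\end{ex}

\begin{rem}
Burago and Ivanov \cite{BI} showed that $S^3$ has no partially hyperbolic diffeomorphism with three invariant bundles. Gogolev, Ontaneda and Rodriguez Hertz \cite{GOR} constructed simply connected examples in dimension six. In dimension four, $S^4$ and $\mathbf CP^2$ are excluded because their tangent bundles do not split. This argument says nothing about $S^2\times S^2$ or K3.

Theorem \ref{t0.1} does not fully settle the existence question for such manifolds. It excludes type (I), but we do not know whether type (II) can occur when $\chi(M)\neq0$.
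\end{rem}

The next two corollaries hold with no assumption on cycles. They apply in particular when $\pi_1(M)$ is finite, since then $\chi(M)>0$.

\begin{cor}\label{c0.4}
Let $\chi(M)\neq0$, and let $f$ be volume preserving and partially hyperbolic. Then $E$ and $F$ have rank two, the unstable foliation is not taut, and there is $C>0$ such that
\[
\operatorname{area}(\Sigma)\leq C\operatorname{length}(\partial\Sigma)
\]
for every compact immersed $C^1$ surface $\Sigma$ tangent to $E$.
\end{cor}

\begin{cor}\label{c0.5}
Under the same assumptions there is $C>0$ such that, for all $n\geq1$,
\begin{equation}\label{0.5}
\int_M\|\Lambda^2Df^n\|\leq C\int_M\|Df^{-n}\| .
\end{equation}
If $f$ is $C^\infty$, then
\begin{equation}\label{0.6}
h_{\rm top}(f)=\lim_{n\to\infty}\frac1n\log\int_M\|Df^{-n}\| .
\end{equation}
\end{cor}

Both formulas fail for a hyperbolic automorphism of $T^4$ with two contracting eigenvalues. Such automorphisms induce diffeomorphisms of Kummer K3 surfaces which are hyperbolic away from sixteen spheres (cf. \cite{GOR,FL}). Corollary \ref{c0.5} shows that no volume preserving partially hyperbolic diffeomorphism of K3 can have the growth rates of these linear maps.

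The topological part of Theorem \ref{t0.1} needs no uniformly expanded bundle.

\begin{thm}\label{t0.6}
Let $f$ have a volume hyperbolic dominated splitting into two plane fields $E$ and $F$. If both are taut, then all the conclusions in {\rm(I)} hold.
\end{thm}

By Bonatti--D\'iaz--Pujals \cite{BDP}, a $C^1$ robustly transitive diffeomorphism has a dominated splitting $E_1\oplus\cdots\oplus E_k$, $k\geq2$, with volume uniformly contracted on $E_1$ and uniformly expanded on $E_k$. This leads to the following consequence.

\begin{cor}\label{c0.7}
Let $\chi(M)\neq0$. Assume that $f$ is $C^1$ robustly transitive, or that it preserves a volume and has a dominated splitting. Then the splitting consists of two plane fields, and one of them carries a null-homologous cycle. In particular, no symplectic form on $M$ is nondegenerate on both.
\end{cor}

Cycles of invariant foliations were introduced into hyperbolic dynamics by Ruelle--Sullivan \cite{RS} and Plante \cite{Pl}. Saghin--Xia \cite{SX} studied the homology carried by the unstable foliation of a partially hyperbolic map. For recent work on $T^4$ with one-dimensional centre, see \cite{UY}.

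In our setting there are two difficulties. First, closed forms $\alpha$ and $\beta$ which are positive on $F$ and on $E$ have uncontrolled components in the other directions, so $\alpha\pm\beta$ may well degenerate. Second, $E$ may be expanded in some directions, so one has no Markov partition, no local product structure and no Margulis measure at hand.

We remove the first difficulty by an adiabatic limit in which $f$ does the rescaling. Pulling back $\alpha$ by $f^n$ and $\beta$ by $f^{-n}$ keeps the forms closed and makes the unwanted components negligible. One gets symplectic forms for both orientations, and they can be chosen with $c_1\cdot[\Omega]=0$. Theorems of Taubes \cite{Ta}, Bauer \cite{Ba} and Li \cite{Li} then restrict the topology. For the second difficulty, we prove a maximum principle which shows that the cycles of $E$ are supported on a repeller.

The construction is an analogue of the pair of oppositely oriented contact structures attached to a three-dimensional Anosov flow by Mitsumatsu \cite{Mi} and Eliashberg--Thurston \cite{ET}. Compare also the symplectic pairs of Bande--Kotschick \cite{BK}. Playing the two orientations of a four-manifold against each other by gauge theory goes back to Kotschick (cf. \cite{Ko}).

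Section \ref{s1} carries out the adiabatic limit and proves Theorem \ref{t0.6}. Section \ref{s2} studies the cycles of $E$, and proves Theorem \ref{t0.1} and the corollaries.

\section{Adiabatic limit and taut splittings}\label{s1}

This section uses only domination and volume hyperbolicity. In Section \ref{s1.1} we recall the duality between cycles and positive forms. In Section \ref{s1.2} we construct the symplectic forms. In Section \ref{s1.3} we deduce Theorem \ref{t0.6}.

Until the end of Section \ref{s2.3} we replace $(M,f)$ by $(\wM,\widehat f)$. Thus $E$ and $F$ are oriented plane fields, $f$ preserves their orientations, and $M$ is oriented by $E\oplus F$. The hypotheses of both theorems pass to iterates and to lifts to finite covers. We fix a continuous metric with $E\perp F$. Constants $c,C>0$ never depend on $n$ or on the point.

\subsection{Cycles and positive forms}\label{s1.1}

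We include the short proof of Sullivan's alternative, since our plane fields are only continuous.

\begin{lemma}[cf. \cite{Su}]\label{t1.1}
Let $P$ be a continuous oriented plane field on $M$.
\begin{itemize}
\item[(i)] $P$ has no cycle if and only if some smooth exact form is positive on $P$.
\item[(ii)] $P$ has no null-homologous cycle if and only if $P$ is taut.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the space of smooth exact two-forms in case (i), and of smooth closed two-forms in case (ii). The cycles in question are the currents \eqref{0.4} which vanish on $\mathcal V$. None exists if $\mathcal V$ contains a form positive on $P$.

Otherwise the subspace $\{\eta(e_P):\eta\in\mathcal V\}$ of $C^0(M)$ misses the open cone of positive functions. By the Hahn--Banach and Riesz theorems, it is annihilated by a nonzero positive measure.
\end{proof}

Any iterate $g$ of $f$ is a $C^1$ limit of smooth maps. Hence, for a smooth closed form $\eta$, the form $g^*\eta$ is a uniform limit of smooth closed forms in the class $g^*[\eta]$. Likewise, $d(g^*\eta)=g^*d\eta$ holds weakly for every smooth form $\eta$.

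It follows that if $S$ is a cycle of $E$ or $F$, then so is $g_*S$. Its support is $g(\supp S)$ and its homology class is $g_*[S]$.

\subsection{Adiabatic limit and symplectic forms}\label{s1.2}

Let $\sigma_E$ and $\sigma_F$ be the area forms of $E$ and $F$, with kernels $F$ and $E$ respectively. Put $\vol=\sigma_E\wedge\sigma_F$. For $n\geq1$ set
\begin{equation}\label{1.1}
\begin{aligned}
u_n&=\det Df^n|_F, & s_n&=\det Df^n|_E,\\
v_n&=\det Df^{-n}|_E, & w_n&=\det Df^{-n}|_F .
\end{aligned}
\end{equation}
Let $m_n$ be the smaller singular value of $Df^n|_F$. Then $\|Df^n|_F\|=u_n/m_n$, and \eqref{0.1} reads $\|Df^n|_E\|\leq C\theta^nm_n$. Therefore
\begin{equation}\label{1.2}
\|Df^n|_E\|\,\|Df^n|_F\|\leq C\theta^nu_n,\qquad s_n\leq C\theta^{2n}u_n .
\end{equation}
If $f$ preserves a volume, then $u_ns_n$ is bounded above and below. In that case \eqref{1.2} gives \eqref{0.2}.

From now on we assume \eqref{0.2}, that is,
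\begin{equation}\label{1.3}
s_n,\ w_n\leq C\theta^n,\qquad u_n,\ v_n\geq c\,\theta^{-n}.
\end{equation}

\begin{lemma}\label{t1.2}
For any continuous two-form $\eta$ one has, uniformly on $M$,
\begin{equation}\label{1.4}
\begin{aligned}
f^{n*}\eta&=u_n\Big(\big(\eta(e_F)\circ f^n\big)\,\sigma_F+O(\theta^n)\Big),\\
f^{-n*}\eta&=v_n\Big(\big(\eta(e_E)\circ f^{-n}\big)\,\sigma_E+O(\theta^n)\Big).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The map $Df^n$ preserves the decomposition
\[
\Lambda^2TM=\Lambda^2F\oplus(E\otimes F)\oplus\Lambda^2E .
\]
It multiplies the first summand by $u_n$. By \eqref{1.2}, it has norm $O(\theta^nu_n)$ on the other two. This is the first formula. The second follows in the same way, because \eqref{0.1} is unchanged when $(f,E,F)$ is replaced by $(f^{-1},F,E)$.
\end{proof}

\begin{prop}\label{t1.3}
Let $\alpha$ and $\beta$ be smooth closed two-forms, positive on $F$ and on $E$ respectively. Then the following hold for all large $n$.
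\begin{itemize}
\item[(i)] One has $\big\langle f^{2n*}[\alpha]\cup[\beta],[M]\big\rangle\geq c\,\theta^{-2n}$. In particular $\beta$ is not exact, and $f^*$ has spectral radius greater than one on $H^2(M;\R)$.
\item[(ii)] There are smooth symplectic forms $\Omega_+$ and $\Omega_-$, inducing the given orientation and the opposite one, such that
\begin{equation}\label{1.5}
[\Omega_\pm]=f^{n*}[\alpha]\pm f^{-n*}[\beta],\qquad c_1(\Omega_\pm)=e(F)\pm e(E).
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
Put $A=f^{n*}\alpha$ and $B=f^{-n*}\beta$. By Lemma \ref{t1.2}, for large $n$,
\begin{equation}\label{1.6}
A\wedge B\geq c\,u_nv_n\,\vol .
\end{equation}
Integrating and using \eqref{1.3}, we get (i).

The squares of $A$ and $B$ are pull-backs of fixed four-forms. So by \eqref{1.3},
\begin{equation}\label{1.7}
\begin{aligned}
|A\wedge A|&\leq Cu_ns_n\leq C\theta^{2n}u_nv_n,\\
|B\wedge B|&\leq Cv_nw_n\leq C\theta^{2n}u_nv_n .
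\end{aligned}
\end{equation}
From \eqref{1.6} and \eqref{1.7}, for large $n$, the form $(A+B)^2$ is positive and $(A-B)^2$ is negative at every point. Moreover,
\[
(A\pm B)(e_F)\geq c\,u_n-Cw_n>0 .
\]
Fix such an $n$. These inequalities are open conditions. Hence they hold for smooth closed forms $\Omega_\pm$ which are uniformly close to $A\pm B$ and lie in the classes \eqref{1.5}.

The bundle $F$ is a symplectic subbundle for $\Omega_\pm$, with its given orientation. Projection along $F$ identifies its symplectic complement with $E$. By the sign of $\Omega_\pm^2$, this identification preserves orientation for $\Omega_+$ and reverses it for $\Omega_-$. This gives the formula for $c_1$.
\end{proof}

\subsection{A vanishing theorem for taut splittings}\label{s1.3}

We use the following two results on a closed symplectic four-manifold $(X,\Omega)$.
\begin{itemize}
\item[(T)] (Taubes \cite[Theorem 0.2]{Ta}) If $b^+(X)\geq2$, the Poincar\'e dual of $-c_1(\Omega)$ is represented by an embedded symplectic surface, possibly empty. In particular, $c_1(\Omega)\cdot[\Omega]=0$ implies $c_1(\Omega)=0$.
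\item[(B)] (Bauer \cite[Corollary 1.2]{Ba}, Li \cite{Li}) If $c_1(\Omega)$ is torsion, then $b^+(X)\leq3$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{t0.6}]
Let $\alpha_0$ and $\beta_0$ be smooth closed forms, positive on $F$ and on $E$. By \eqref{1.3}, for large $k$ the form $f^{k*}\alpha_0-\alpha_0$ is positive on $F$, and $f^{-k*}\beta_0-\beta_0$ is positive on $E$. After smoothing, we get smooth closed forms $\alpha$ and $\beta$, positive on $F$ and on $E$, with
\[
[\alpha]=(f^{k*}-1)[\alpha_0],\qquad [\beta]=(f^{-k*}-1)[\beta_0].
\]
The map $f^*$ preserves the intersection form and fixes $e(E)$ and $e(F)$. Hence these two classes are orthogonal to every iterate of $[\alpha]$ and of $[\beta]$. The forms of Proposition \ref{t1.3} therefore satisfy
\begin{equation}\label{1.8}
c_1(\Omega_\pm)\cdot[\Omega_\pm]=0 .
\end{equation}

The existence of $\Omega_\pm$ gives $b^+\geq1$ and $b^-\geq1$. If $b_2=2$, the intersection form has determinant $-1$, so it has exactly two isotropic lines and both are rational. Its group of integral isometries is then finite. This contradicts Proposition \ref{t1.3}(i). Thus $b_2\geq3$.

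Orient $M$ so that $b^+\geq2$. By \eqref{1.8} and (T), the form $\Omega_\pm$ which induces this orientation has $c_1=0$. So $M$ is spin, and $b^+\leq3$ by (B). The signature $\sigma=b^+-b^-$ is at most $2$, and it is divisible by $16$ by Rokhlin's theorem. Hence $\sigma\leq0$, and $b^-\geq b^+\geq2$.

We may now apply (T) and (B) to the opposite orientation. The other form also has $c_1=0$, and $b^-\leq3$. It follows that $|\sigma|\leq1$, so $\sigma=0$.

Finally, $0=c_1^2=2\chi+3\sigma$ gives $\chi=0$. Therefore $b_1=1+b^+\in\{3,4\}$. The statement on the spectral radius is Proposition \ref{t1.3}(i).
\end{proof}

\section{Centre-stable cycles and the dichotomy}\label{s2}

We now show that, for the maps in Theorem \ref{t0.1}, a single cycle of $E$ makes both bundles taut. In Section \ref{s2.1} we turn a cycle of one bundle into a closed form which is nonnegative on the other. In Section \ref{s2.2} we determine the supports of the cycles of $E$. Section \ref{s2.3} contains the proof of Theorem \ref{t0.1}, and Section \ref{s2.4} the proofs of the corollaries.

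\subsection{Smoothing of cycles}\label{s2.1}

\begin{lemma}\label{t2.1}
Let $S$ be a cycle of $E$. There is a smooth closed two-form $\omega_S$ such that $\omega_S(e_F)\geq0$ on $M$ and $\omega_S(e_F)>0$ on $\supp S$. The same holds with $E$ and $F$ exchanged.
\end{lemma}

\begin{proof}
We use de Rham's regularization. Take smooth vector fields $X_1,\dots,X_k$ which span $TM$ at every point. For $t\in\R^k$, let $\varphi_t$ be the time-one map of $\sum t_iX_i$. Choose a ball $U$ about $0\in\R^k$ so small that, for all $x\in M$:
\begin{itemize}
\item the map $t\mapsto\varphi_t(x)$ is a submersion on $U$;
\item the four-vector $D\varphi_t(e_E(x))\wedge e_F(\varphi_t(x))$ is positive for $t\in U$.
\end{itemize}
Take $\rho\in C_c^\infty(U)$ with $\rho\geq0$ and $\rho(0)>0$, and a smooth positive volume form $\Theta$ on $M$. Integration along the fibres of the submersions gives bivectors $b(x,y)\in\Lambda^2T_yM$ such that, for every two-form $\eta$,
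\begin{equation}\label{2.1}
\int_U\rho(t)\,\eta\big(D\varphi_t(e_E(x))\big)\,dt=\int_{M}\eta\big(b(x,y)\big)\,\Theta(y).
\end{equation}
Here $b$ is smooth in $y$, and all its $y$-derivatives are continuous in $(x,y)$. By the choice of $U$, we have $b(x,y)\wedge e_F(y)\geq0$. The inequality is strict for $x=y$, and hence near the diagonal.

Let $\mu$ be the measure of $S$. Put
\[
\bar b(y)=\int_M b(x,y)\,d\mu(x),\qquad \omega_S=i_{\bar b}\Theta .
\]
Then $\omega_S$ is smooth, and by \eqref{2.1},
\[
\int_M\omega_S\wedge\eta=\int_U\rho(t)\,S(\varphi_t^*\eta)\,dt .
\]
The right side vanishes for exact $\eta$, so $\omega_S$ is closed. The function $\omega_S(e_F)=\Theta(\bar b\wedge e_F)$ is nonnegative, and it is positive on $\supp\mu$.
\end{proof}

\subsection{The support of a centre-stable cycle}\label{s2.2}

The following maximum principle takes the place of integrability of $E$.

\begin{lemma}\label{t2.2}
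Let $S$ be a cycle of $E$, and let $h$ be a smooth function near $x_0\in\supp S$. If $h|_{\supp S}$ has a local maximum at $x_0$, then $dh$ vanishes on $E_{x_0}$.
\end{lemma}

\begin{proof}
Suppose not. Subtracting $h(x_0)+|x-x_0|^2$ in a chart, we may assume that the maximum is strict and equal to zero. Choose a smooth function $h_1$ and a small closed ball $B$ about $x_0$ such that $dh\wedge dh_1$ is positive on $E$ over $B$, and $h<-\varepsilon$ on $\supp S\cap\partial B$ for some $\varepsilon>0$.

Let $\kappa:\R\to\R$ be smooth and nondecreasing, with $\kappa=0$ on $(-\infty,-\varepsilon]$ and $\kappa'(0)>0$. Let $\psi$ be a smooth function supported in the interior of $B$, equal to one near the compact set $\supp S\cap B\cap\{h\geq-\varepsilon\}$. Since $S$ is closed,
\[
0=S\big(d(\psi\,\kappa(h)\,dh_1)\big)=\int_B\kappa'(h)\,(dh\wedge dh_1)(e_E)\,d\mu .
\]
The last integrand is nonnegative, and it is positive near $x_0\in\supp\mu$. This is a contradiction.
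\end{proof}

From here until the end of Section \ref{s2.3}, the map $f$ satisfies the hypotheses of Theorem \ref{t0.1}.

\begin{prop}\label{t2.3}
Let $S$ be a cycle of $E$. Then $\bigcup_{n\in\Z}f^n(\supp S)$ is dense in $M$, and $E$ has a cycle with full support.
\end{prop}

\begin{proof}
Choose $c_n>0$ so small that $S^*=\sum_{n\in\Z}c_nf^n_*S$ has finite mass. Then $S^*$ is a cycle of $E$. Its support $K$ is the closure of $\bigcup_nf^n(\supp S)$, so $f(K)=K$. We must show that $K=M$.

By \eqref{0.3} there is $N$ with $\|Df^{-N}|_F\|\leq1/4$. Take a smooth Riemannian metric so close to our continuous one that $|Df^{-N}v|\leq|v|/3$ for every vector $v$ orthogonal to $E$ in the new metric. Since $f$ is $C^1$, there is $\delta>0$, less than the injectivity radius, such that
\begin{equation}\label{2.2}
d\big(f^{-N}(\exp_xv),f^{-N}(x)\big)\leq |v|/2\qquad\text{if } v\perp E_x,\ |v|\leq\delta .
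\end{equation}

Let $d(y,K)\leq\delta$, and let $x\in K$ be a point nearest to $y$. Write $y=\exp_xv$ with $|v|=d(y,K)$. Lemma \ref{t2.2}, applied to $S^*$ and $h=-d(y,\cdot)^2$, shows that $v\perp E_x$. By \eqref{2.2} and the invariance of $K$,
\begin{equation}\label{2.3}
d\big(f^{-N}(y),K\big)\leq\tfrac12\,d(y,K).
\end{equation}

If $K\neq M$, then by connectedness there is a point $y$ with $0<r=d(y,K)<\delta$. By \eqref{2.3}, an $(r/4)$-pseudo-orbit of $f^{-N}$ starting at $y$ stays within distance $3r/4$ of $K$ after its first step. So $y$ is not chain recurrent for $f^{-N}$. But $f$ and $f^{-N}$ have the same chain recurrent set, which is all of $M$. Hence $K=M$.
\end{proof}

\subsection{Proof of Theorem \ref{t0.1}}\label{s2.3}

We first recall that the unstable bundle always has a cycle (cf. \cite{Pl}).

\begin{lemma}\label{t2.4}
The bundle $F$ carries a cycle.
\end{lemma}

\begin{proof}
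Otherwise Lemma \ref{t1.1} gives a smooth one-form $\xi$ with $d\xi$ positive on $F$. By the unstable manifold theorem \cite{HPS}, there is an oriented $C^1$ embedding $\iota$ of the closed unit disc which is tangent to $F$. Let $D_r$ be the disc of radius $r$, and put
\[
a_n(r)=\int_{D_r}u_n\circ\iota .
\]
By \eqref{0.3} we have $\|Df^n|_F\|\leq C\theta^nu_n$. So Stokes' formula gives
\[
c\,a_n(r)\leq\int_{D_r}(f^n\circ\iota)^*d\xi=\int_{\partial D_r}(f^n\circ\iota)^*\xi\leq C\theta^na_n'(r).
\]
Hence $a_n(1)\geq\exp(c\,\theta^{-n})\,a_n(1/2)$. This is impossible for large $n$, because $a_n(1/2)\geq c$ and $a_n(1)\leq C^n$.
\end{proof}

\begin{prop}\label{t2.5}
If $E$ carries a cycle, then $E$ and $F$ are taut.
\end{prop}

\begin{proof}
By Proposition \ref{t2.3}, the bundle $E$ has a cycle with full support. The closed form attached to it by Lemma \ref{t2.1} is positive on $F$. So $F$ is taut.

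Let $T$ be a cycle of $F$, given by Lemma \ref{t2.4}. The function $\omega_T(e_E)$ is nonnegative on $M$, and positive on a nonempty open set $O$. Let $S$ be any cycle of $E$. By Proposition \ref{t2.3}, the support of $f^n_*S$ meets $O$ for some $n\in\Z$. Then $(f^n_*S)(\omega_T)>0$, so $[S]\neq0$. By Lemma \ref{t1.1}(ii), $E$ is taut.
\end{proof}

If $E$ carries a cycle, then (I) holds by Proposition \ref{t2.5} and Theorem \ref{t0.6}.

If $E$ carries no cycle, Lemma \ref{t1.1}(i) gives an exact form $\beta$ positive on $E$. Proposition \ref{t1.3}(i) then shows that $F$ is not taut. By Lemma \ref{t1.1}(ii), $F$ carries a null-homologous cycle, and (II) holds.

The two cases exclude each other by Lemma \ref{t1.1}(ii). This proves Theorem \ref{t0.1}. \qed

\subsection{Proofs of the corollaries}\label{s2.4}

Assume $\chi(M)\neq0$. The Euler class of an oriented bundle of odd rank is torsion. Passing to a finite cover, we see that $TM$ has no subbundle of odd rank. So every dominated splitting of $TM$ consists of exactly two plane fields.

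\begin{proof}[Proof of Corollary \ref{c0.4}]
Case (I) is excluded, so (II) holds. Thus $F$ is not taut, and some exact form $d\xi$ is positive on $E$ over $\wM$. The preimage $\widehat\Sigma$ of $\Sigma$ in $\wM$ is oriented by $E$, and
\[
c\operatorname{area}(\widehat\Sigma)\leq\int_{\widehat\Sigma}d\xi=\int_{\partial\widehat\Sigma}\xi\leq C\operatorname{length}(\partial\widehat\Sigma). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{c0.5}]
It suffices to prove \eqref{0.5} for $(\wM,\widehat f)$ and for large $n$. We again write $(M,f)$ for this pair. Let $d\xi$ be positive on $E$, and let $\eta$ be any smooth two-form, not necessarily closed, which is positive on $F$. By Lemma \ref{t1.2} and Stokes' formula,
\begin{equation}\label{2.4}
c\int_Mu_n\leq\int_Mf^{n*}\eta\wedge d\xi=-\int_Mf^{n*}(d\eta)\wedge\xi\leq C\int_M\|\Lambda^3Df^n\| .
\end{equation}
An invertible linear map $L$ between Euclidean four-spaces satisfies $\|\Lambda^3L\|=|\det L|\,\|L^{-1}\|$. So, by a change of variables, the last integral in \eqref{2.4} equals $\int_M\|Df^{-n}\|$. Since $\|\Lambda^2Df^n\|\leq Cu_n$ by \eqref{1.2}, we obtain \eqref{0.5}.

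For a $C^\infty$ map, Kozlovski's formula \cite{Kz} states that
\[
h_{\rm top}(f)=\lim_{n\to\infty}\frac1n\log\int_M\max_{0\leq j\leq4}\|\Lambda^jDf^n\| .
\]
For $j=0,1,2,4$ we have $\|\Lambda^jDf^n\|\leq Cu_n$. By \eqref{2.4}, the integral in this formula is therefore comparable to $\int_M\|\Lambda^3Df^n\|=\int_M\|Df^{-n}\|$. This gives \eqref{0.6}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c0.7}]
The splitting consists of two plane fields. It is volume hyperbolic, by \cite{BDP} in the robustly transitive case and by \eqref{1.2} in the volume preserving case. By Theorem \ref{t0.6}, one of the two bundles is not taut. It carries a null-homologous cycle by Lemma \ref{t1.1}(ii).

A symplectic form which is nondegenerate on both bundles would, up to sign, be positive on each of them over $\wM$. Both would then be taut, so no such form exists.
\end{proof}

\end{document}
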